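# Bose–Einstein Condensation for Trapped Bosons at Arbitrary Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ trapped bosons in $\mathbb R^3$ with a repulsive interaction of finite range, which may have a hard core. We prove that the ground state exhibits Bose–Einstein condensation in the thermodynamic limit at every density, with no smallness condition. The same holds for grand canonical Gibbs states at low positive temperature. For hard spheres of diameter $a$ in a harmonic trap, beyond the Gross–Pitaevskii regime, condensation occurs if and only if $Na^6$ stays bounded. For fixed $Na^6\ge1$ the condensate fraction is of order $(Na^6)^{-2/3}$.

## 1. Introduction and Main Results

The Hamilton operator studied in this paper is

$$H_N=\sum_{j=1}^N\Big[-\Delta_{x_j}+\frac NL V_{ext}(x_j)\Big]+\sum_{i<j}L^2V(L(x_i-x_j))\tag{1.1}$$

on $L^2_s(\mathbb R^{3N})$. The interaction has range of order $1/L$, so the gas parameter is measured by

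$$\varrho=N/L^3 .$$

Let $\gamma_N^{(1)}$ be the one-particle reduced density of the ground state, with trace one. Following Penrose and Onsager [PO], condensation means that $\|\gamma_N^{(1)}\|$ stays bounded away from zero.

The choice $L=N$ is the Gross–Pitaevskii regime, where $\varrho=N^{-2}$. Condensation in this regime was proved by Lieb and Seiringer [LS]. The optimal rate was obtained in [BBCS] on the torus and in [NNRT] for traps with small scattering length. Brennecke, Schlein and Schraven [BSS] removed that restriction. Larger systems, still with $\varrho\to0$, are treated in [ABS, F, J].

The thermodynamic limit corresponds to fixed $\varrho$. Here, recent unrefereed manuscripts of OpenAI [O1–O4] establish condensation, and Bogoliubov's depletion formula, for the homogeneous gas at sufficiently small density.

All these results require the gas to be dilute. We show that in a trap this requirement can be dropped. We assume:

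$$\begin{aligned}
(1)\;&V\ge0\text{ is radial, vanishes for }|x|>1\text{, and is bounded below by a positive constant near }0;\\
&\text{for some }r_0\in[0,1],\ V=\infty\text{ on }\{|x|\le r_0\}\text{ and }V\text{ is integrable on }\{|x|>r_0\};\\
(2)\;&V_{ext}\text{ is continuous},\ \min V_{ext}=0,\text{ and }V_{ext}(x)\to\infty\text{ as }|x|\to\infty .
\end{aligned}\tag{1.2}$$

Hard spheres are the case $r_0=1$. The allowed configurations form a connected set, as one sees by dilating them. Hence the ground state is unique and non-negative.

**Theorem 1.1.** *Assume (1.2). Let $N\to\infty$ and $N/L\to\infty$, with $\varrho$ bounded. Then, for every $\varphi\in L^2(\mathbb R^3)$ that is positive almost everywhere,*

$$\liminf\,\langle\varphi,\gamma_N^{(1)}\varphi\rangle>0 .$$

*In particular, the ground state is condensed in the thermodynamic limit for every $\varrho\in(0,\infty)$.*

For hard spheres this range is optimal, and the order of the condensate fraction can be determined.

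**Theorem 1.2.** *Consider hard spheres with $V_{ext}(x)=|x|^2$. Let $N\to\infty$ and $N/L\to\infty$.*

*(i) $\liminf\|\gamma_N^{(1)}\|>0$ if and only if $\varrho$ stays bounded.*

*(ii) There are absolute constants $c,C>0$ such that, for fixed $\varrho\ge1$, every weak limit point $\gamma_\infty$ of $\gamma_N^{(1)}$ satisfies*

$$c\,\varrho^{-5/3}\le\|\gamma_\infty\|\le C\varrho^{-5/3}.$$

In units of the oscillator length, the diameter $a$ satisfies $Na^6=\varrho^{5/2}$ and $Na=(N/L)^{5/4}$. Thus condensation extends from the Gross–Pitaevskii scale $a\sim N^{-1}$ exactly up to $a\sim N^{-1/6}$.

The last theorem concerns positive temperature. We write $\varphi_L=L^{-3/2}\varphi(\cdot/L)$.

**Theorem 1.3.** *Assume (1.2) and $V_{ext}(x)/\log|x|\to\infty$. There is $c>0$, depending only on $V$, with the following property. Fix any $\mu>0$ and $0<T\le c\min(\mu,1)$. Consider the grand canonical Gibbs state with one-particle operator $-\Delta+V_{ext}(x/L)$, pair potential $V$, chemical potential $\mu$ and temperature $T$. Its one-particle density matrix $\gamma$ satisfies $\operatorname{tr}\gamma=O(L^3)$ and*

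$$\liminf_{L\to\infty}L^{-3}\langle\varphi_L,\gamma\varphi_L\rangle>0$$

*for every $\varphi\in L^2(\mathbb R^3)$ that is positive almost everywhere.*

*Remark:* However dense the centre of the cloud is, a macroscopic shell near its edge is dilute. We prove long-range order in that shell, with no information on the phase of the core. For hard spheres, Theorem 1.2(ii) shows that the shell carries the correct order of the condensate. This picture is due to Griffin and Stringari [GS] for the surface of helium. It was observed numerically for trapped hard spheres by DuBois and Glyde [DG]. We do not decide whether a *homogeneous* dense gas condenses, and we do not show that the condensate density in the core is exactly zero.

*Remark:* The scheme of Section 5 is that of [O1], adapted to hard spheres in [O2]. One reconnects Brownian paths along a random route, detours around bad cells, and bounds a second moment in a reversed configuration, with a stricter test for cells. The cell scale and the use of localization and exponential tilts for occupation numbers also appear there. The random routes go back to [BPP, HM]. No result of [O1–O4] is used. The new ingredients are:

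- the identification of the chemical potential at arbitrary density;
- local estimates that are insensitive to the core;
- a kernel inequality (Lemma 4.2) that deletes all conflicting paths and handles hard cores and positive temperature together;
- the upper bounds of Section 6.

## 2. The Dilute Shell

We dilate by $L$ and divide energies by $L^2$. The pair potential becomes $V$ and the trap becomes $W=\varrho V_{ext}(\cdot/L)$.

Let $H=\bigoplus_MH_M$ be the resulting operator on the bosonic Fock space, and let $H^0$ be the same operator without $W$. Let $E_M$ be the ground state energy of $H_M$, and $\psi$ the ground state of $H_N$. We write $\mathcal N$ for the number of particles, $\mathcal N_\Lambda$ for the number in $\Lambda$, and $d\Gamma$ for second quantization. The density matrix $\gamma$ of $\psi$, with trace $N$, has a non-negative kernel, and $\langle\varphi,\gamma^{(1)}_N\varphi\rangle=N^{-1}\langle\varphi_L,\gamma\varphi_L\rangle$.

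**Lemma 2.1.** *Let $\langle\cdot\rangle$ be the expectation in the ground state of $H_M$, and let $d=d(x)$ be the distance from $x$ to the nearest particle. Let $\varphi$ be real, Lipschitz and compactly supported. Let $F$ be bounded and Lipschitz, with $F=0$ on $[0,1]$. Then*

$$\int(E_{M+1}-E_M-W)\varphi^2\langle F(d)^2\rangle\le\int\big\langle2|\nabla\varphi|^2F(d)^2+3\varphi^2F'(d)^2\big\rangle,\tag{2.1}$$

$$\big\langle d\Gamma\big((E_M-E_{M-1}-W)\varphi^2+|\nabla\varphi|^2\big)\big\rangle\ge0 .\tag{2.2}$$

*Let $\Lambda$ be the $2$-neighbourhood of $\operatorname{supp}\varphi$. If $\|\varphi\|=1$ and $n_\varphi=\|\varphi\|_\infty^2\langle\mathcal N_\Lambda\rangle\le c$, then*

$$E_{M+1}-E_M\le\sup_{\operatorname{supp}\varphi}W+C\|\nabla\varphi\|^2+Cn_\varphi .\tag{2.3}$$

*For every $A>0$, the Neumann and Dirichlet energies of $H^0$, with $k$ particles in a cube of side $b\ge1$, satisfy*

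$$E^{Neu}\ge Ab^{-2}(k-C_Ab),\qquad E^{Dir}\le Ck(b^{-2}+kb^{-3}),\tag{2.4}$$

*the second bound for $k\le cb^3$.*

*Proof.* Ground state energies do not change if the symmetry constraint is dropped. For a ground state $\Phi$ and a bounded Lipschitz function $f$,

$$\langle f\Phi,(H_M-E_M)f\Phi\rangle=\|\Phi\nabla f\|^2 .\tag{2.5}$$

The trial state $\varphi(x)F(d(x))\Phi$ gives (2.1), because the new particle does not interact. The choice $F(d)=\min(1,(d-1)_+)$ gives (2.3). Iterating (2.3) inside a cube gives the Dirichlet bound. For (2.2), take $f=\varphi(x_1)$ in (2.5) and use $H_M\ge W(x_1)+E_{M-1}$.

Let $\mathfrak a>0$ be the scattering length of $V$, and put $Y=4\pi k\mathfrak a^3/(3b^3)$. The Lieb–Yngvason bound [LSSY, Theorem 2.4] states that $E^{Neu}\ge4\pi\mathfrak ak^2b^{-3}(1-CY^{1/17})$ if $Y$ is small and $b/\mathfrak a>C'Y^{-6/17}$. For large $b$ it applies to $k_0=\lceil Ab/\mathfrak a\rceil$ and gives $E^{Neu}\ge Ak_0/b^2$. Superadditivity in $k$ then yields (2.4). For bounded $b$, the positivity of $V$ near $0$ gives $E^{Neu}\ge ck^2-Ck$. ∎

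We use localization in the following form. Let $\chi_0^2+\chi_1^2=1$, where $\chi_0$ vanishes within distance one of an open set $D$, possibly empty. Let $\mathcal U$ be the isometry of the Fock space into its tensor square induced by $f\mapsto\chi_0f\oplus\chi_1f$. Put

$$U=(\mu-W)\chi_1^2+|\nabla\chi_0|^2+|\nabla\chi_1|^2 .$$

The IMS formula and $V\ge0$ give

$$H-\mu\mathcal N+d\Gamma(U)\ge\mathcal U^*\big[(H^{out}-\mu\mathcal N)\otimes1+1\otimes H^0\big]\mathcal U .\tag{2.6}$$

Here $H^{out}$ is the Dirichlet restriction of $H$ to the points at distance more than one from $D$. Let $E^D_m$ be the Dirichlet energy of $m$ particles in $D$, including $W$. Since $E_k^{out}+E^D_m\ge E_{k+m}$, we obtain

$$H_M-\mu M+d\Gamma(U)\ge\min_{M'\le M+m}(E_{M'}-\mu M')+\mu m-E^D_m+\mathcal U^*(1\otimes H^0)\mathcal U .\tag{2.7}$$

The last term dominates the Neumann energy in any family of disjoint cubes on which $\chi_1=1$.

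The theorems rest on three propositions. The first, proved in Appendix A, says that a trapped gas has a sharp chemical potential at every density.

**Proposition 2.2.** *Under the assumptions of Theorem 1.1, every subsequence has a further subsequence along which, for some $\bar\mu>0$,*

$$\mu:=\max_{M<N}(E_{M+1}-E_M)=\varrho(\bar\mu+o(1)).$$

*For every fixed $A$, we have $E_{M+1}-E_M\ge\mu-o(\varrho)$ uniformly in $N\le M\le AN$. For every $s>0$, the expected number of particles in $\{W\ge\varrho(\bar\mu+s)\}$ is $o(N)$.*

For the Gibbs state we set $\varrho=1$, $\bar\mu=\mu$ and $N=L^3$. In both cases, for $0<\bar\nu\le\bar\mu/4$, we define the shell

$$\mathcal S=\{x:\bar\nu<\bar\mu-V_{ext}(x)<2\bar\nu\},\qquad\nu=\varrho\bar\nu .$$

**Proposition 2.3.** *There are $\nu_0,c>0$, depending only on $V$, with the following property. Let $\nu\le\nu_0$, and let $O_1,O_2\subset\mathcal S$ be disjoint open sets. Suppose that every point of $O_1$ is joined to every point of $O_2$, inside $\mathcal S$, by the graph of a $3$-Lipschitz function of the first coordinate. Consider either the ground state, along a subsequence as in Proposition 2.2, or the Gibbs state with $T\le c\nu$. Then, for every $0\le\varphi\in L^2(\mathbb R^3)$,*

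$$\liminf N^{-1}\langle\varphi_L,\gamma\varphi_L\rangle\ge c\,\bar\nu\int_{O_1}\varphi\int_{O_2}\varphi .$$

*The Gibbs state also satisfies $\operatorname{tr}\gamma=O(L^3)$.*

**Proposition 2.4.** *Consider hard spheres with $V_{ext}=|x|^2$.*

*(a) Fix $\varrho\ge1$ and a subsequence as in Proposition 2.2. Then $c\varrho^{2/3}\le\bar\mu\le C\varrho^{2/3}$, and every weak limit point satisfies*

$$\|\gamma_\infty\|\le\frac C\varrho\int_{|x|^2\le\bar\mu}\big(1+\varrho(\bar\mu-|x|^2)\big)^{-9/8}dx .$$

*(b) If $N\to\infty$ and $\varrho\to\infty$, then $\|\gamma_N^{(1)}\|\to0$.*

Proposition 2.3 is proved in Sections 4 and 5, and Proposition 2.4 in Section 6.

## 3. Proof of Theorems 1.1, 1.2 and 1.3

For Theorem 1.1 it suffices to argue along subsequences as in Proposition 2.2. Choose $\bar\nu\le\bar\mu/4$ with $\bar\nu\sup\varrho\le\nu_0$. The shell is open and non-empty. It therefore contains a ball, and this ball contains two small cubes $O_1,O_2$ joined by segments of slope at most three. Proposition 2.3 gives the claim. Theorem 1.3 follows in the same way, with $\bar\nu=\min(\nu_0,\mu/4)$.

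Theorem 1.2(i) follows from Theorem 1.1 and Proposition 2.4(b). For (ii), pass to a further subsequence and put $R=\sqrt{\bar\mu}\asymp\varrho^{1/3}$. Proposition 2.4(a) gives

$$\|\gamma_\infty\|\le C\varrho^{-2}R\le C\varrho^{-5/3}.$$

For the lower bound take $\bar\nu=c/\varrho$, with a small absolute constant $c$. Let

$$O_1=\{x\in\mathcal S:\ -R/3<x_1<-R/6,\ |x_2|<R/6,\ x_3>0\},$$

and let $O_2$ be its mirror image in $\{x_1=0\}$. Both sets have volume at least $c\bar\nu R$. Join two points by interpolating $x_2$ and $|x|$ linearly in $x_1$. This curve stays in $\mathcal S$. On it $x_3\ge0.6R$, $|x_2'|\le1$ and $|x_3'|\le2.4$, so it is admissible. Proposition 2.3, applied to the normalized indicator of $O_1\cup O_2$, gives

$$\|\gamma_\infty\|\ge c\bar\nu^2R\ge c\varrho^{-5/3}.\qquad∎$$

## 4. Analysis of the Closed Paths

Fix $x_0\in O_1$, $y_0\in O_2$, and a compact neighbourhood $\mathcal C\subset\mathcal S$ of a curve joining them. Put

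$$\ell=\kappa\nu^{-1/2}.$$

The parameters are chosen in the order $\kappa,\varepsilon,\delta,\nu_0$. Thus $\ell$ is as large as needed in terms of $\varepsilon$ and $\delta$, and the limit $N\to\infty$ is taken last. Constants $c,C$ depend only on $V$, while $C_\delta$ may also depend on $\varepsilon$ and $\delta$.

For $z\in\ell\mathbb Z^3$, let $Q_z$ be the cube of side $\ell$ centred at $z$, and let $B_z=B(z,2\ell)$. A *site* is a point of $\mathcal R=12\ell\mathbb Z^3\cap L\mathcal C$.

We have $L/\ell\to\infty$ and $N=(\kappa^2/\bar\nu)\,\ell\,(L/\ell)^3$. For large $N$, the bounds $\nu\le\mu-W\le2\nu$ hold within a distance proportional to $L$ from $\mathcal R$. Since $\mu-W\le\mu$ everywhere, it follows that

$$\mu-W(x)\le C\ell^{-2}(1+|x-z|/\ell)\qquad(x\in\mathbb R^3,\ z\in\mathcal R).\tag{4.1}$$

### 4.1 Occupation numbers

For the Gibbs state, let $\beta=1/T\ge8\ell^2$ and $\mathsf F(Y)=-\beta^{-1}\log\operatorname{tr}e^{-\beta Y}$. For the ground state, let $\beta=\infty$ and $\mathsf F(Y)=\inf\operatorname{spec}Y$, and restrict the Fock space to $\mathcal N\le N$. Set

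$$K=H-\mu\mathcal N-\mathsf F_0,\qquad\mathsf F_0=\mathsf F(H-\mu\mathcal N).$$

For $\beta=\infty$, the definition of $\mu$ gives $\mathsf F_0=E_N-\mu N$, so $K\psi=0$. Let $\|\cdot\|_*$ be the Schatten norm with exponent $\beta/\ell^2$. Let $g_z=e^{-|\cdot-z|/\ell}$, and $G_S=d\Gamma(\sum_{z\in S}g_z)$ for $S\subset\mathcal R$.

**Lemma 4.1.** *There is $c_0>0$ such that, for every non-empty $S\subset\mathcal R$,*

$$\|e^{G_S/\ell}e^{-\ell^2K}\|_*\le e^{C|S|},\qquad\big\|\mathbf 1(\mathcal N_{Q_z}<2c_0\ell\ \ \forall z\in S)\,e^{-\ell^2K}\big\|_*\le e^{-c\ell|S|}.$$

*Proof.* Write $Y\succeq0$ if $\mathsf F(Y)\ge0$. These operators form a convex set. It contains $K$ and is stable under adding non-negative operators.

Let $\Lambda$ be a union of $n$ cubes $Q_z$ at distance $o(L)$ from $\mathcal R$, and let $\Lambda^+$ include the adjacent cubes. Choose a function $0\le g\le1$, supported in $\bigcup_{z\in S}Q_z$, equal to one on the concentric cubes of side $\ell/2$, and with $|\nabla g|^2\le C\ell^{-2}g$. We claim that, for every $A$,

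$$K-A\ell^{-2}(\mathcal N_\Lambda-C_A\ell n)+C_1\ell^{-2}\mathcal N_{\Lambda^+}\succeq0,\tag{4.2}$$

$$K+C\ell^{-2}d\Gamma(g)-c\ell^{-1}|S|\succeq0,\tag{4.3}$$

$$K-\mathcal N+O(N)\succeq0,\tag{4.4}$$

with $C_1$ independent of $A$.

*Ground state.* The bound (4.4) is trivial. For (4.2), use (2.7) with $m=0$ and (2.4), where $\chi_1=1$ on $\Lambda$ and $\chi_1$ is supported in $\Lambda^+$.

For (4.3), let $D$ be the union of the cubes of side $\ell/4$ centred at $S$. Let $\chi_1$ be supported in the cubes of side $\ell/2$, and put $\lfloor\ell\rfloor$ particles in each cube of $D$. With $m=\lfloor\ell\rfloor|S|$, (2.4) gives

$$\mu m-E^D_m\ge m(\nu-C\ell^{-2})\ge m\nu/2,$$

once $\kappa$ is fixed large enough. By Proposition 2.2, the minimum in (2.7) is at least $\mathsf F_0-m\nu/4$. This proves (4.3).

*Gibbs state.* Use (2.6) with the same cutoffs, and the min–max principle. Restricting to product states gives

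$$\mathsf F(H^{out}-\mu\mathcal N)\ge\mathsf F_0+\mu m-E^D_m .$$

In the second tensor factor, spend half of $H^0$ on (2.4) and keep $d\Gamma(-\Delta/2+\ell^{-2})$. The added mass term only increases the constants in front of $\mathcal N_{\Lambda^+}$ and $d\Gamma(g)$. As $\beta\ge\ell^2$, Neumann bracketing bounds the free energy of this ideal gas below by $-C\ell^{-2}$ per cube. This loss is absorbed in (4.2) and (4.3).

Finally, (2.4) with $b=1$ gives $H-(\mu+1)\mathcal N\ge\frac12d\Gamma(-\Delta+W+1)-O(L^3)$. Since $\mathsf F_0\le0$, the Golden–Thompson inequality yields (4.4). The Peierls–Bogoliubov inequality then gives $\operatorname{tr}\gamma=O(L^3)$.

*Conclusion.* Let $\Lambda_j$ consist of the cubes within $j$ steps of $S$, diagonal steps included, and let $j_0=\lfloor\sqrt{L/\ell}\rfloor$. Then

$$G_S\le C\sum_{j\le j_0}e^{-j/2}\mathcal N_{\Lambda_j}+Ce^{-j_0/2}\mathcal N .$$

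Take $A=2C_1+1$. Form the convex combination of (4.2) for $\Lambda_j$ with weights $e^{-j/2}/6$, of (4.4) with weight $C\ell^{-2}e^{-j_0/2}$, and of $K$. Since $e^{-j_0/2}N=o(\ell)$, we find

$$K-c\ell^{-2}G_S+C\ell^{-1}|S|\succeq0 .\tag{4.5}$$

Now let $G$ be $G_S$ or $d\Gamma(g)$, and put $\Phi_t=e^{\lambda tG/\ell^2}e^{-tK}\Phi$. For $t\le\ell^2$,

$$\tfrac12\partial_t\|\Phi_t\|^2\le-\big\langle\Phi_t,\big(K-(\lambda+C\lambda^2)\ell^{-2}G\big)\Phi_t\big\rangle .$$

It follows that

$$\|e^{\lambda G}e^{-\ell^2K}\|_*\le\exp\big[-\ell^2\,\mathsf F\big(K-(\lambda+C\lambda^2)\ell^{-2}G\big)\big].$$

For $\beta<\infty$, apply the differential inequality to the exterior powers of each particle sector. This bounds the products of the largest singular values, and hence the Schatten norm.

The first claim follows with $\lambda=1/\ell$, by interpolating between (4.5) and $K\succeq0$. A small negative $\lambda$ and (4.3) give $\|e^{-|\lambda|d\Gamma(g)}e^{-\ell^2K}\|_*\le e^{-c\ell|S|}$. This implies the second claim for small $c_0$. ∎

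### 4.2 Deleting paths

Let $\tau$ be an even integer in $[\delta\ell^2,2\delta\ell^2]$. On paths $\eta:[0,\tau]\to\mathbb R^3$, let $d\eta=da\,db\,\mathbb B_{ab}(d\eta)$. Here $\mathbb B_{ab}$ is the Brownian bridge measure from $a$ to $b$, with total mass $e^{\tau\Delta}(a,b)$.

Configurations of points and of paths are finite sets. On sets of $M$ paths we use the measure $d\omega=d\eta_1\cdots d\eta_M/M!$, and similarly for points. Then

$$\int d\omega\sum_{\eta_1,\dots,\eta_k\in\omega\text{ distinct}}f(\omega\setminus\{\eta_i\},\eta_1,\dots,\eta_k)=\int d\omega\,d\eta_1\cdots d\eta_k\,f(\omega,\eta_1,\dots,\eta_k).\tag{4.6}$$

The Feynman–Kac weight of $e^{-\tau K}$ is

$$w(\omega)=\exp\Big(\tau\mathsf F_0+\int_0^\tau\Big[\sum_{\eta\in\omega}(\mu-W(\eta(t)))-\sum_{\{\eta,\eta'\}\subset\omega}V(\eta(t)-\eta'(t))\Big]dt\Big).$$

For $j=1,2,3$, let $\mathcal G_j$ be the set of operators $\Theta=e^{-j\ell^2K}\Theta'e^{-j\ell^2K}$. Here $\Theta'$ preserves the number of particles, has a non-negative kernel, and has Schatten norm at most one for the exponent $p_j$ given by

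$$1/p_j=1-(2j\ell^2+\tau)/\beta .$$

By Hölder's inequality, $\mathcal G_3\subset\mathcal G_2\subset\mathcal G_1$, and the measure

$$\mathbb M_\Theta(d\omega)=\Theta(\omega(\tau),\omega(0))\,w(\omega)\,d\omega$$

has mass $\operatorname{tr}e^{-\tau K}\Theta\le1$.

Let $\Theta_0=|\psi\rangle\langle\psi|$ for the ground state and $\Theta_0=e^{-(\beta-\tau)K}$ for the Gibbs state. Then $\Theta_0\in\mathcal G_3$, and $\mathbb P=\mathbb M_{\Theta_0}$ is a probability measure.

**Lemma 4.2.** *Let $\Theta\in\mathcal G_{j+1}$, with $j\in\{1,2\}$. Let $(z_i)$ and $(z_i')$ be lists of $k$ sites, each containing no site more than twice. There is $\widetilde\Theta\in\mathcal G_j$ such that*

$$\Theta(X\cup\{y_i\},X'\cup\{y_i'\})\le\widetilde\Theta(X,X')\prod_{i=1}^kC\ell^{-2}e^{C(|y_i-z_i|+|y'_i-z'_i|)/\ell}.$$

*Proof.* Put $t=j\ell^2$, and let $k_t$ be the kernel of $e^{-t(-\Delta+W-\mu)}$. Dropping the interactions of $k$ paths gives, for $\Phi\ge0$,

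$$(e^{-tK}\Phi)(X\cup\{y_i\})\le\Big(e^{-tK}\prod_ia(k_t(y_i,\cdot))\Phi\Big)(X),$$

where $a(f)$ is the annihilation operator. By (4.1) and the Gaussian tails of the bridge,

$$k_t(y,\cdot)\le C\ell^{-3}e^{C|y-z|/\ell}g_z .$$

By Cauchy–Schwarz, with $S$ the set of the $z_i$,

$$\Big\|\prod_ia(g_{z_i})\Phi\Big\|^2\le(C\ell^3)^k\Big\langle\Phi,\prod_id\Gamma(g_{z_i})\Phi\Big\rangle\le(C\ell^4)^k\|e^{G_S/\ell}\Phi\|^2 .$$

Lemma 4.1 gives $\|\prod_ia(g_{z_i})e^{-\ell^2K}\|_*\le(C\ell^2)^k$. Apply these bounds on both sides of $\Theta$ and use Hölder's inequality. ∎

Let $m(\eta)$ be the number of successive displacements of length $\ell$ completed by $\eta$ before time $\tau$. By the strong Markov property, a Brownian path has $m\ge j$ with probability at most $(Ce^{-c/\delta})^j$.

Let $\Theta\in\mathcal G_2$ and let $(z_i)$ be as in Lemma 4.2. Let $f\ge0$ vanish unless each $\eta_i$ visits $B(z_i,10\ell)$. Then (4.6), (4.1) and Lemma 4.2 give

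$$\mathbb M_\Theta\Big[\sum_{\text{distinct}}f(\eta_1,\dots,\eta_k)\Big]\le\int f\prod_{i=1}^kC\ell^{-2}e^{Cm(\eta_i)}d\eta_i .\tag{4.7}$$

### 4.3 Good sites

Two paths *meet* if they are within distance one at some common time. A path is *regular* if it oscillates by at most $\log\ell$ on each interval $[j,j+1]$, $j\in\mathbb N_0$. A path $o$ is *resident* at $z$ if it is regular, $o(0)\in Q_z$ and $m(o)=0$. It then stays in $B_z$.

Let $e=(z,z')$ be a directed nearest-neighbour edge of $12\ell\mathbb Z^3$, and let $a\in B_z$, $b\in B_{z'}$. Define a law $\pi_e$ on paths from $a$ to $b$ as follows. Choose the position at time $\tau/2$ uniformly in $Q_{(z+z')/2}$, and join it to $a$ and $b$ by Brownian bridges. The law of the first half does not depend on $b$, and that of the second half does not depend on $a$. Moreover,

$$d\pi_e/d\mathbb B_{ab}\le C_\delta\ell^3 .$$

Such a path, or half of it, is *tame* if it is regular and stays within $3\ell$ of the moving point $z+(t/\tau)(z'-z)$. For small $\delta$ and large $\ell$, the path is tame with $\pi_e$-probability at least $1-\varepsilon$.

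For $a,b\in B_z$ define

$$\begin{aligned}h_z(a,b;\eta)={}&\mathbf 1(|a-\eta(0)|\le\sqrt\ell)+\sum_{e\text{ out of }z}\pi_e(\text{the first half, from }a,\text{ is tame and meets }\eta)\\
&+\mathbf 1(|b-\eta(\tau)|\le\sqrt\ell)+\sum_{e\text{ into }z}\pi_e(\text{the second half, to }b,\text{ is tame and meets }\eta).\end{aligned}$$

We have $h_z\le14$, and $h_z$ vanishes unless $\eta$ visits $B(z,10\ell)$. In particular it vanishes if $\eta$ is resident at another site.

**Lemma 4.3.** *(a) Let $\eta$ be regular, with $|a-\eta(0)|>\sqrt\ell$ and $|b-\eta(\tau)|>\sqrt\ell$. Then $h_z(a,b;\eta)\le\ell^{-1/5}$. The same bound holds for the probability that a normalized bridge from $a$ to $b$ is regular and meets $\eta$.*

*(b) For $A\ge1$ and $\delta\le\delta(A)$, we have $\int h_z(a,b;\eta)A^{m(\eta)}d\eta\le C\tau$.*

*Proof.* (a) Consider the first half; the second is symmetric. Regular paths starting $\sqrt\ell$ apart cannot meet before time $t_1=c\sqrt\ell/\log\ell$. If they meet during $[j,j+1]$, they are within $1+2\log\ell$ at time $j$. For either law, the position at time $j\le\tau/2$ has density at most $Cj^{-3/2}$. The total probability is therefore at most $Ct_1^{-1/2}\log^3\ell=o(\ell^{-1/5})$.

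(b) Fix the half-path $\xi$. Meeting during $[j,j+1]$ forces $|\eta(j)-\xi(j)|\le1+\operatorname{osc}\eta+\operatorname{osc}\xi$, with oscillations taken on that interval. Integrate first over translations of $\eta$, then over its increments and over $\xi$. For small $\delta$ the Brownian mean of $A^{2m}$ is at most two, so each interval contributes at most $C$. The two indicators contribute $C\ell^{3/2}\le C\tau$. ∎

The *cost* of a resident $o\in\omega$ at $z$ is

$$\sum_{\eta\in\omega\setminus\{o\}}h_z(o(0),o(\tau);\eta).$$

A resident is *usable* if its cost is at most $2\varepsilon$. Let $n_z$ be the number of paths starting in $Q_z$, and $n_z^{us}$ the number of usable residents. The site $z$ is

- *good* if $n_z\ge c_0\ell$ and $n_z^{us}\ge(1-2\varepsilon)n_z$, and *bad* otherwise;
- *excellent* if $n_z\ge2c_0\ell$ and at least $(1-\varepsilon)n_z$ residents have cost at most $\varepsilon$.

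These notions depend only on the paths visiting $B(z,10\ell)$.

**Lemma 4.4.** *Given small $\varepsilon>0$, the following holds for small $\delta$ and large $\ell$.*

*(a) An excellent site is good. It remains good if a bounded number of paths visiting $B(z,10\ell)$ are deleted and a bounded number of regular ones are added.*

*(b) For $\Theta\in\mathcal G_2$ and $S\subset\mathcal R$, we have $\mathbb M_\Theta(\text{no site of }S\text{ is excellent})\le\varepsilon^{|S|}$.*

*Proof.* (a) Residents of cost at most $\varepsilon$ have $\sqrt\ell$-separated initial points, and likewise final points. By Lemma 4.3(a), an added path raises their cost by at most $\ell^{-1/5}$, with at most $C$ exceptions.

(b) Let $X_z$ be the number of non-residents starting in $Q_z$, and $Y_z$ the sum of the costs of the residents. If $z$ is not excellent, then

$$n_z<2c_0\ell,\qquad\text{or}\qquad X_z\ge\varepsilon c_0\ell,\qquad\text{or}\qquad Y_z\ge\varepsilon^2c_0\ell .$$

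At least a third of the sites of $S$ satisfy the same alternative. By a union bound, it suffices to show that a given alternative holds on all of a given set $S$ with measure at most $\alpha^{|S|}$, where $\alpha$ is as small as we wish.

For the first alternative, use Lemma 4.1 and Hölder's inequality. For the second, (4.7) gives

$$\mathbb M_\Theta\Big[\prod_{z\in S}X_z\Big]\le\big(\ell\,(Ce^{-c/\delta}+o_{\ell\to\infty}(1))\big)^{|S|},$$

and Markov's inequality applies.

For the third, fix a large $A$ and expand $\prod_{z\in S}(AY_z/\ell)$ as a sum over pairs $(o_z,\eta_z)$. The $o_z$ are distinct, and none of them equals any $\eta_{z'}$. Group the sites that share the same $\eta_z$, and assign this path to the first site of its group. Each site then carries at most two paths, so (4.7) applies. Put

$$v_z(\eta)=\ell^{-3}\int_{o\text{ resident at }z}h_z(o(0),o(\tau);\eta)\,do\le14 .$$

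Summing over the groupings gives

$$\mathbb M_\Theta\Big[\prod_{z\in S}\frac{AY_z}\ell\Big]\le\prod_{z\in S}\Big[1+\frac{CA}{\ell^2}\int e^{Cm(\eta)}v_z(\eta)\prod_{z'}\big(1+CAv_{z'}(\eta)\big)d\eta\Big].$$

At most $C(1+m(\eta))$ of the numbers $v_{z'}(\eta)$ are non-zero. By Lemma 4.3(b), each bracket is at most $1+(CA)^C\delta\le2$ for small $\delta$. We may therefore take $\alpha=2/(A\varepsilon^2c_0)$. ∎

## 5. Analysis of the Open Paths

Let $u,v$ be the sites nearest to $Lx_0$ and $Ly_0$. Our aim is the bound

$$\int_{B_u\times Q_v}\gamma(x,y)\,dx\,dy\ge C_\delta^{-1}\ell^4\qquad\text{for large }N.\tag{5.1}$$

Distances between sites are measured in the supremum norm, in units of $12\ell$. Two sites at distance one are *$*$-adjacent*. Let $n$ be the distance between the first coordinates of $u$ and $v$. It tends to infinity with $N$.

### 5.1 Random guides

**Lemma 5.1.** *There is a random nearest-neighbour path $\mathsf g$ from $u$ to $v$, of length at most $Cn$, whose distance from the lattice points outside $\mathcal R$ is at least proportional to $n$. There is an absolute $\theta>0$ such that two independent copies satisfy*

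$$\mathbb Ee^{\theta I}\le2,\qquad I=\sum_{p\in\mathsf g,\ p'\in\mathsf g'}2^{-|p-p'|}.$$

*Proof.* Let $\xi_{jk}$ be independent and uniform in $[-1,1]^2$, and put

$$\mathsf s(t)=\sum_{j\ge0}\sum_k2^{2j/3}\xi_{jk}\,(1-|2^{-j}t-k|)_+ ,$$

keeping only the tent functions supported in $[0,n]$. This function vanishes at $0$ and $n$, has a bounded Lipschitz constant, and is $O(n^{2/3})$.

Parametrize the curve from $u$ to $v$ by its first coordinate, and add $\mathsf s$ to the other two coordinates. Round to the lattice and connect successive points by shortest paths. Then

$$I\le C\sum_{t=0}^nZ_t,\qquad Z_t=e^{-c|\mathsf s(t)-\mathsf s'(t)|}.$$

Given $0\le t_1<\dots<t_k\le n$, set $t_0=0$ and $d_i=\min(t_i-t_{i-1},n-t_i)$. If $d_i\ge2$, choose a tent with $d_i/4<2^j\le d_i/2$ and value at least $1/2$ at $t_i$. It is supported in $(t_{i-1},n)$. Averaging $Z_{t_i}$ over its coefficient gives at most $Cd_i^{-4/3}$. Doing so in decreasing order of $i$ yields

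$$\mathbb E\prod_iZ_{t_i}\le\prod_iC(1+d_i)^{-4/3}.$$

Hence $\mathbb Ee^{\theta I}\le\mathbb E\prod_t(1+C\theta Z_t)\le\sum_k(C\theta)^k\le2$. ∎

### 5.2 Opening a configuration

Draw $\omega$ from $\mathbb P$ and, independently, a guide $\mathsf g$. Enlarge $\mathsf g$ by all $*$-clusters of bad sites that intersect it. Consider the self-avoiding nearest-neighbour paths of good sites from $u$ to $v$ that stay within distance one of the enlarged set. The *route* $\mathsf r$ is the first of these in a fixed order. If there is none, we abort.

We use Kesten's theorem [T]. For a finite $*$-connected set in $\mathbb Z^3$, consider the $*$-adjacent outside points that can be joined to infinity by a nearest-neighbour path avoiding the set. These points form a connected set.

We can therefore follow $\mathsf g$ and go around each bad cluster. This succeeds unless a cluster contains or encloses $u$ or $v$, or a cluster intersecting $\mathsf g$ reaches the boundary of $\mathcal R$. There are at most $C^s$ connected sets of size $s$ through a given site. By Lemma 4.4(b), the probability of failure is at most

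$$2\sum_{s\ge1}s(C\varepsilon)^s+o(1).$$

Given the route, we proceed as follows.

1. At each $z\in\mathsf r\setminus\{v\}$, choose a usable resident $o_z$ uniformly. Let $a_z,b_z$ be its initial and final points. Choose $b_v=y$ uniformly in $Q_v$.
2. For each edge $e=(z,z')$ of $\mathsf r$ except the last, draw a new path $\eta_e$ from $a_z$ to $b_{z'}$. Use the law $\pi_e$, conditioned on being tame and meeting no path of $\omega\setminus\{o_z,o_{z'}\}$. By usability, this event has probability at least $1-5\varepsilon$.
3. For the last edge $e=(z,v)$, draw $\eta_*=\eta_e$ from $\pi_e$. Abort unless it is tame and meets no path of $\omega\setminus\{o_z\}$.

By (4.7) and Lemma 4.3(b), the probability of aborting in step 3 is at most $3\varepsilon+C\delta$. The whole procedure thus succeeds with probability at least $1/2$.

The new paths do not meet each other. Indeed, the moving points of two different edges of $\mathsf r$ stay $12\ell/\sqrt2>6\ell+1$ apart.

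The output is the triple $(\sigma,\eta_*,x)$, where $\sigma=(\omega\setminus\{o_z\})\cup\{\eta_e\}$ and $x=b_u$. It satisfies

$$\sigma(0)=\omega(0),\qquad(\sigma(\tau)\setminus\{y\})\cup\{x\}=\omega(\tau).$$

On triples with $\eta_*\in\sigma$, $y=\eta_*(\tau)\in Q_v$ and $x\in B_u$, define the measure

$$\mathbb O=\Theta_0\big((\sigma(\tau)\setminus\{y\})\cup\{x\},\sigma(0)\big)\,w(\sigma)\,d\sigma\,dx .$$

By the Feynman–Kac formula, its total mass $|\mathbb O|$ is the left side of (5.1).

Let $t_e$ be the density, with respect to $\mathbb B_{a_zb_{z'}}$, of the law used for $\eta_e$, restricted to success. Applying (4.6) twice, we see that the output has the following density with respect to $\mathbb O$:

$$q=\mathbb E_{\mathsf g}\sum_{\mathsf r}\sum_{(\eta_e)\subset\sigma}\int\prod_z\mathbb B_{a_zb_z}(do_z)\,\frac{w(\omega)}{w(\sigma)}\,\Pi,\tag{5.2}$$

$$\Pi=\mathbf 1(\mathsf r\text{ is the route for }\mathsf g,\omega)\;\ell^{-3}\prod_z\frac{\mathbf 1(o_z\text{ usable in }\omega)}{n_z^{us}(\omega)}\prod_et_e(\eta_e).$$

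Here the last $\eta_e$ equals $\eta_*$, the points $a_z,b_z$ are read off from $(\eta_e)$ and $x$, and $\omega=(\sigma\setminus\{\eta_e\})\cup\{o_z\}$. Cauchy–Schwarz gives

$$\tfrac14\le|\mathbb O|\int q^2\,d\mathbb O .\tag{5.3}$$

### 5.3 The second moment

**Proposition 5.2.** *We have $\int q^2d\mathbb O\le C_\delta\ell^{-4}$.*

*Proof.* Insert two copies of (5.2), and mark the second by primes. Both use the same $(\sigma,\eta_*,x)$.

*Step 1: the reversed configuration.* A tame path determines its edge. Let $J$ be the set of edges with $\eta_e=\eta_e'$. It contains the last edge.

Call $z\in(\mathsf r\cap\mathsf r')\setminus\{v\}$ a *defect* if $z=u$, if $z$ is an endpoint of an edge of $J$, or if $o_z$ meets $o'_z$. Let $\mathcal D$ be the set of defects, and $\mathcal D_c$ the set of those that are defects only for the last reason. Then

$$2\le|\mathcal D|-|\mathcal D_c|\le2|J| .\tag{5.4}$$

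Let $\sigma^0$ be $\sigma$ without all the paths $\eta_e,\eta'_e$. Define

$$\zeta=\sigma^0\cup\{o_z:z\notin\mathcal D\}\cup\{o_z':z\notin\mathcal D\}.$$

On the support of $\Pi\Pi'$, the paths $\eta_e,\eta_e'$ meet no other path of $\sigma$. Outside $\mathcal D$, no $o_z$ meets any $o'_{z'}$. Each of these old and new paths has one-body weight $e^{\int(\mu-W)}\in[1,2]$. Dropping the interactions of the old paths at the defects, we obtain

$$w(\omega)w(\omega')/w(\sigma)\le4^{|\mathcal D|}w(\zeta).\tag{5.5}$$

Use (4.6) to integrate separately over $\sigma^0$ and the distinct new paths. For $z\notin\mathcal D$, the points $a_z,b_z$ are not shared with the other copy, and $da_z\,db_z\,\mathbb B_{a_zb_z}(do_z)=do_z$. The same is true for primes. By (4.6) again, these old paths combine with $d\sigma^0$ into $d\zeta$ and a sum over elements of $\zeta$.

Besides $y$, there remain the list $Y$ of distinct points $a_z,a_z'$ and the list $Y'$ of distinct points $b_z,b'_z$, for $z\in\mathcal D$. Each edge of $J$ identifies two initial points. Each edge of $J$ other than the last identifies two final points, and also $b_u=b'_u$. Both lists therefore have length

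$$k=2|\mathcal D|-|J| .$$

We arrive at

$$\int q^2d\mathbb O\le\mathbb E_{\mathsf g,\mathsf g'}\sum_{\mathcal D,J}4^{|\mathcal D|}\int d\zeta\,w(\zeta)\int dY\,dY'\;\Theta_0(\zeta(\tau)\cup Y',\zeta(0)\cup Y)\,\Xi .\tag{5.6}$$

Each point of $Y$ and $Y'$ ranges over the ball of its site. The quantity $\Xi$ is obtained from $\Pi\Pi'$, restricted to the given $\mathcal D$ and $J$, by

- summing over $\mathsf r,\mathsf r'$, and over $o_z,o'_z\in\zeta$ for $z\notin\mathcal D$;
- integrating over $y\in Q_v$;
- integrating the old paths at the defects, and the distinct new paths, against their bridge measures.

*Step 2: the routes.* Fix $\zeta,\mathcal D,\mathsf g,\mathsf g'$. Let $\mathcal X$ be the set of sites that are not excellent for $\zeta$.

The configurations $\omega$ and $\zeta$ differ by boundedly many regular paths near each site. All of these lie within $3\ell$ of the edges of $\mathsf r'$. Consequently:

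- the bad sites of $\omega$ belong to $\mathcal X$, by Lemma 4.4(a);
- at a site at distance at least two from $\mathsf r'$, the paths visiting $B(z,10\ell)$ are the same in $\omega$ and $\zeta$.

The same statements hold for $\omega'$ and $\mathsf r$.

Divide $\mathcal X\cup\mathcal D$ into components by joining sites at distance at most three. Let $\Sigma$ be the union of the components within distance three of both guides. Let $\Omega$ be the union of $\mathsf g$ and the components intersecting it, and define $\Omega'$ likewise. The routes $\mathsf r,\mathsf r'$ stay within distance one of $\Omega,\Omega'$ respectively.

Any site of $\mathcal X\cup\mathcal D$ within distance three of both $\Omega$ and $\Omega'$ belongs to $\Sigma$. This has three consequences.

First, $\mathcal D\subset\Sigma$.

Second, $\mathsf r$ is determined by which sites within distance one of $\Omega$ are good for $\omega$. Such a site outside $\mathcal X$ is good. Such a site in $\mathcal X\setminus\Sigma$ is at distance at least three from $\mathsf r'$, so its status is determined by $\zeta$. Hence $(\mathsf r,\mathsf r')$ belongs to a list of at most $4^{|\Sigma|}$ pairs, which depends only on $\zeta,\mathcal D,\mathsf g,\mathsf g'$.

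Third, call a site of one route *exposed* if it is within distance one of the other route. An exposed site is near a pair $p\in\Omega$, $p'\in\Omega'$ with $|p-p'|\le3$. Either both points lie on the guides, or one of them lies in $\Sigma$. The number of exposed sites is therefore at most $C(|\Sigma|+I)$.

*Step 3: the bound on $\Xi$.* Fix a pair of routes from the list, and drop the route indicators in $\Pi\Pi'$.

At a site that is not exposed, the selection probability is determined by $\zeta$, and its sum over $o_z\in\zeta$ is at most one. On an edge with no exposed endpoint, $t_e$ is determined by $\zeta$ and the two selected paths, and its integral is at most one.

At an exposed site $z\notin\mathcal D$ we have $n_z(\omega)=n_z(\zeta)$. Since $z$ is good for $\omega$, the selection probability is at most

$$\frac{\mathbf 1(o_z\text{ resident at }z)}{(1-2\varepsilon)\,n_z(\zeta)} .$$

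On edges with an exposed endpoint we use $t_e\le(1-5\varepsilon)^{-1}d\pi_e/d\mathbb B$. The same bounds apply to the primed copy. After these replacements, the two copies no longer depend on each other. Integrating the new paths and then summing the selections outside $\mathcal D$ costs at most $e^{C\varepsilon(|\Sigma|+I)}$.

The remaining factors are the following.

- Each defect gives two selection probabilities, each at most $C/\ell$, and two bridge masses, each at most $C_\delta\ell^{-3}$.
- Each $z\in\mathcal D_c$ gives a further $\ell^{-1/5}$, by Lemma 4.3(a). Indeed, $a_z'\in\omega(0)$ and $b'_z\in\omega(\tau)$, so the usability of $o_z$ separates them from $a_z$ and $b_z$ by more than $\sqrt\ell$.
- Each $e\in J$ has a second density $t'_e\le C_\delta\ell^3$.
- The integral over $y$ gives $\ell^{-6}\ell^3$.

Altogether,

$$\Xi\le\mathbf 1(\mathcal D\subset\Sigma)\,C^{|\Sigma|}e^{C\varepsilon I}\,C_\delta^{|\mathcal D|}\,\ell^{-8|\mathcal D|+3|J|-3-|\mathcal D_c|/5}.\tag{5.7}$$

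*Step 4: summation.* By Lemma 4.2, the kernel in (5.6) is at most $(C\ell^{-2})^k\,\widetilde\Theta(\zeta(\tau),\zeta(0))$, with $\widetilde\Theta\in\mathcal G_2$. The integrals over $Y,Y'$ give $(C\ell^3)^{2k}$. Combining these factors with the last two factors in (5.7), and using (5.4), we get

$$C_\delta^{|\mathcal D|}\,\ell^{-3-|J|-|\mathcal D_c|/5}\le C_\delta^{|\mathcal D|}\,\ell^{-4-(|\mathcal D|-2)/5}\le C_\delta'\,\ell^{-4}\,\varepsilon^{|\mathcal D|}$$

for large $\ell$.

Now sum over the possible values of $\Sigma$. No site of $\Sigma\setminus\mathcal D$ is excellent for $\zeta$, so Lemma 4.4(b) bounds the integral over $\zeta$ by $\varepsilon^{|\Sigma\setminus\mathcal D|}$. Given $\Sigma$, there are at most $C^{|\Sigma|}$ choices of $(\mathcal D,J)$. Thus

$$\int q^2d\mathbb O\le C'_\delta\,\ell^{-4}\,\mathbb E_{\mathsf g,\mathsf g'}\Big[e^{C\varepsilon I}\sum_\Sigma(C\varepsilon)^{|\Sigma|}\Big].$$

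The sum runs over sets all of whose components are within distance three of both guides. A component near $p\in\mathsf g$ and $p'\in\mathsf g'$ has at least $\max(1,|p-p'|/3-1)$ sites. Hence

$$\sum_\Sigma(C\varepsilon)^{|\Sigma|}\le\exp\Big(\sum_{p,p'}\ \sum_{s\ge\max(1,|p-p'|/3-1)}(C\varepsilon)^s\Big)\le e^{C\varepsilon I}.$$

The constants in these exponents do not depend on $\varepsilon$ or $\delta$. For small $\varepsilon$, Lemma 5.1 completes the proof. ∎

### 5.4 Proof of Proposition 2.3

The bound (5.3) and Proposition 5.2 give (5.1). The parameters $\varepsilon$ and $\delta$ are now fixed in terms of $V$, so the constant in (5.1) does not depend on $x_0,y_0$.

Let $\varphi\ge0$ be continuous with compact support. The sets $B_u\times Q_v$ are disjoint, and $\gamma(x,y)\ge0$. Write the sum over $(u,v)$ as $(L/12\ell)^6$ times an integral over $(x_0,y_0)$. Since $L^3\ell^{-2}/N=\bar\nu/\kappa^2$, Fatou's lemma gives

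$$\liminf N^{-1}\langle\varphi_L,\gamma\varphi_L\rangle\ge c\bar\nu\int_{O_1}\varphi\int_{O_2}\varphi .$$

The operators $N^{-1}\gamma$ are uniformly bounded, so this extends to all $0\le\varphi\in L^2$. ∎

## 6. Analysis of the Dense Core

We now consider hard spheres. Let $\rho_c$ be the maximal density of a set with mutual distances at least one. A large cube or ball $\Lambda$ contains at most $(\rho_c+o(1))|\Lambda|$ such points, and periodic sets come arbitrarily close to this density. As in [PO], we use that a particle can be moved only to a place where there is room for it.

### 6.1 Proof of Proposition 2.4(a)

By Proposition 2.2, for every $s>0$ all but $o(N)$ particles lie in the ball of radius $(\sqrt{\bar\mu}+s)L$. Hence $\varrho\le C\bar\mu^{3/2}$. Spreading $\varphi$ in (2.3) over a ball of radius $C\varrho^{1/3}L$ gives $\bar\mu\le C\varrho^{2/3}$.

Let $O$ be a cube and $\Lambda=LO$. Suppose that $\lambda\le\mu-W\le\lambda+1$ on the concentric cube of twice the size, where $\lambda$ exceeds a large absolute constant. We claim that

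$$\limsup|\Lambda|^{-2}\|a(\mathbf 1_\Lambda)\psi\|^2\le C\lambda^{-9/8}.\tag{6.1}$$

*Density and kinetic energy.* Apply (2.7) with $D=\Lambda$ and with $\chi_1$ supported within distance two of $\Lambda$. Because of the hard core, the boundary layer contributes $O(L^2)$.

To bound $E^D_m$, dilate a densest packing by $1+s$, with $s=\lambda^{-1/3}$. Confine one particle to a ball of radius $s/2$ around each of its points. Then $m\ge(\rho_c-Cs)|\Lambda|$ and $\mu m-E^D_m\ge m(\lambda-Cs^{-2})$. With Proposition 2.2 we obtain

$$H_N-E_N\ge\mathcal K_\Lambda+\lambda(\rho_c|\Lambda|-\mathcal N_\Lambda)-C\lambda^{2/3}|\Lambda|,\tag{6.2}$$

where $\mathcal K_\Lambda$ is the kinetic energy in $\Lambda$. In particular, $\langle\mathcal K_\Lambda\rangle\le C\lambda^{2/3}|\Lambda|$.

Next, smooth $\mathcal N_\Lambda$ over a boundary layer of unit width. Apply (6.2) to $\psi$ multiplied by a Lipschitz function of this smoothed count divided by $|\Lambda|$. By (2.5), the left side is $O(L^{-4})$. Therefore, with probability tending to one,

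$$\rho_c|\Lambda|-\mathcal N_\Lambda\le C\lambda^{-1/3}|\Lambda| .\tag{6.3}$$

*Free volume.* Put $\omega_0=\sqrt{\lambda/12}$ and $r=\omega_0^{-1}\log\lambda$. Define the random sets

$$\Lambda_1=\{x\in\Lambda:1<d(x)\le1+r\},\qquad\Lambda_2=\{x\in\Lambda:d(x)>1+r\}.$$

A maximal $1$-separated subset of $\Lambda_1$ can be added to the configuration. It therefore has at most $\rho_c|\Lambda|-\mathcal N_\Lambda+o(|\Lambda|)$ points. The unit balls around them cover $\Lambda_1$, and each such ball meets $\Lambda_1$ in a volume at most $Cr$. On the event (6.3), we conclude that $|\Lambda_1|\le Cr\lambda^{-1/3}|\Lambda|$.

For $\Lambda_2$, use (2.1) with $F(d)=\sinh(\omega_0\min((d-1)_+,r))$ and with a cutoff $\varphi$ between $\Lambda$ and the doubled cube. We have $F'^2\le\omega_0^2(1+F^2)$, and $E_{N+1}-E_N-W\ge\lambda/2$ on $\operatorname{supp}\varphi$. Hence $\int\varphi^2\langle F^2\rangle\le C|\Lambda|$, which gives $\langle|\Lambda_2|\rangle\le C\lambda^{-2}|\Lambda|$.

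Let $\mathcal N'$ count the particles in $\Lambda$ that have a neighbour within distance $1+r$. The wave function vanishes at contact, and the spherical shells of width $r$ have bounded overlap. The Poincaré inequality along radii therefore gives

$$\langle\mathcal N'\rangle\le Cr^2\langle\mathcal K_\Lambda\rangle+O(L^2)\le Cr^2\lambda^{2/3}|\Lambda| .$$

*Conclusion.* In $a(\mathbf 1_\Lambda)\psi$, split the integral according to whether the removed particle lies in the set $\Lambda_1$ or $\Lambda_2$ of the remaining particles. Removing one particle changes these volumes by at most $C$. By Cauchy–Schwarz,

$$\|a(\mathbf 1_\Lambda)\psi\|^2\le2\big\langle(|\Lambda_1|+C)\mathcal N'\big\rangle+2\big\langle(|\Lambda_2|+C)\mathcal N_\Lambda\big\rangle\le C\big(r^3\lambda^{1/3}+\lambda^{-2}+o(1)\big)|\Lambda|^2 .$$

Since $r^3\lambda^{1/3}\le C\lambda^{-7/6}\log^3\lambda$, this proves (6.1).

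For any cube, $\|a(\mathbf 1_\Lambda)\psi\|^2\le|\Lambda|\langle\mathcal N_\Lambda\rangle\le C|\Lambda|^2$. The left side is $o(|\Lambda|^2)$ if $\overline O\subset\{|x|^2>\bar\mu\}$.

Approximate a continuous compactly supported $\varphi$ by step functions on small cubes. The triangle inequality and the preceding bounds give

$$\|\gamma_\infty^{1/2}\varphi\|\le C\varrho^{-1/2}\int_{|x|^2\le\bar\mu}|\varphi|\,\big(1+\varrho(\bar\mu-|x|^2)\big)^{-9/16}dx .$$

The claim follows by Cauchy–Schwarz. ∎

### 6.2 Proof of Proposition 2.4(b)

Let $B$ be the centred ball with $\rho_c|B|=N$, and let $R$ be its radius. The trap potential at distance $R$ is of order $\varrho^{5/3}\to\infty$. Trial states built on nearly optimal periodic packings have bounded kinetic energy per particle. Hence

$$\int_0^\infty2r\,\langle\mathcal N_{\{|x|>r\}}\rangle\,dr=\Big\langle\sum_i|x_i|^2\Big\rangle\le(1+o(1))\rho_c\int_B|x|^2 .$$

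By the packing bound, the range $r\le R$ already contributes $(1-o(1))\rho_c\int_B|x|^2$. Thus $\langle\mathcal N_{\{|x|>(1+s)R\}}\rangle=o(N)$ for every $s>0$. Using the packing bound once more, $\langle\mathcal N_{B^c}\rangle=o(N)$. Consequently, the expected number of spheres that can be added inside $B$ is $o(N)$.

Let $\lambda$ be the largest eigenvalue of $\mathbf 1_B\gamma\mathbf 1_B$, with normalized eigenfunction $\varphi$. A unit ball contains boundedly many particles, so $\varphi^2$ has mass at most $C/\lambda$ in every unit ball. After one particle is removed, the free volume in $B$ is covered by $o(N)$ unit balls in expectation. Cauchy–Schwarz gives

$$\lambda=\|a(\varphi)\psi\|^2\le N\cdot(C/\lambda)\cdot o(N).$$

Therefore $\|\gamma\|\le\lambda+\langle\mathcal N_{B^c}\rangle=o(N)$. ∎

## Appendix A. Properties of the Ground State Energy

We prove Proposition 2.2. Note that $L^{-2}=o(\varrho)$.

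Spreading $\varphi$ in (2.3) over a ball whose radius is a large multiple of $L$ gives

$$0\le E_{M+1}-E_M\le C_A\varrho\qquad(M\le AN).\tag{A.1}$$

Along a subsequence, $E_{\lfloor tN\rfloor}/(\varrho N)$ therefore converges locally uniformly to a function $e(t)$, with $e(0)=0$.

*The function $e$ is convex.* Choose lengths $\varrho^{-1/2}\ll b_1\ll b_2\ll L$ and a cubic grid of mesh $b_2$. Shrink its cubes by one unit, and let $E_k^\alpha$ be the Dirichlet energy of $k$ particles in the cube $\alpha$, including $W$.

Given $M_1,M_2\le AN$, translate the grid so that both ground states have, in expectation, $o(N)$ particles within distance $b_1$ of the faces. Apply the IMS formula with transition width $b_1$, and discard the particles assigned to the faces. For $i=1,2$ this gives a probability distribution on occupation numbers $(k_\alpha)$, with $\sum k_\alpha\le M_i$. Under it, the mean of

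$$\sum_\alpha E^\alpha_{k_\alpha}+C_A\varrho\Big(M_i-\sum_\alpha k_\alpha\Big)$$

is at most $E_{M_i}+o(\varrho N)$. For each $i$, pick a realization not exceeding the mean.

Apply (2.4) with $b\asymp\varrho^{-1/2}$ and an arbitrarily large constant. It shows that $\max_\alpha k_\alpha=o(N)$ in both realizations.

Now choose one of the two realizations independently in each cube, with probability $1/2$. The total particle number has variance $o(N^2)$, and different cubes do not interact. With (A.1) we obtain

$$E_{\lfloor(M_1+M_2)/2\rfloor}\le\tfrac12(E_{M_1}+E_{M_2})+o(\varrho N).$$

*We have $e(t)>0$ for $t>0$.* Cover $\{W\le\varrho\}$ by cubes of side $b=s\varrho^{-1/2}$, with $s$ large. By (2.4) with $A=1$, and since $W>\varrho\ge b^{-2}$ outside these cubes,

$$E_M\ge b^{-2}(M-CN/s^2).$$

*The edge of the cloud.* Let $M/N\to t>0$, and let $\bar\mu_t>0$ be a subgradient of $e$ at $t$. In (2.7) take $\mu=\varrho\bar\mu_t$, $m\le N$, and cutoffs varying on the scale $L$. The minimum is at least $E_M-\mu M-o(\varrho N)$. In the ground state of $H_M$ we get

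$$\langle d\Gamma((\mu-W)\chi_1^2)\rangle\ge\mu m-E^D_m-o(\varrho N).$$

With $m=0$, this shows that $\{V_{ext}(\cdot/L)\ge\bar\mu_t+s\}$ contains $o(N)$ particles for every $s>0$.

Next let $D/L$ be a small cube on whose closure $V_{ext}<\bar\mu_t$, and let $m$ be a small multiple of $N$. By (2.4), $\mu m-E_m^D\ge c'\varrho N$ with some $c'>0$. So every open subset of $\{V_{ext}<\bar\mu_t\}$, dilated by $L$, contains a positive fraction of the particles.

*The increments.* Fix $s>0$ and use test functions varying on the scale $L$. Apply (2.3) with $\varphi$ supported where $\bar\mu_t<V_{ext}(\cdot/L)<\bar\mu_t+s$. Then $n_\varphi=o(\varrho)$, and

$$E_{M+1}-E_M\le\varrho(\bar\mu_t+s+o(1)).$$

Apply (2.2) for $M+1$ particles, with $\varphi$ supported where $\bar\mu_t-s<V_{ext}(\cdot/L)<\bar\mu_t$. Then $\langle d\Gamma(\varphi^2)\rangle\ge c'N$, and

$$E_{M+1}-E_M\ge\varrho(\bar\mu_t-s-o(1)).$$

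Thus $(E_{M+1}-E_M)/\varrho\to\bar\mu_t$ whenever $M/N\to t>0$. If $M/N\to0$, then (2.3), applied near a minimum of $V_{ext}$, shows that the limit is zero.

The subgradients $\bar\mu_t$ are non-decreasing in $t$. By compactness of bounded intervals of $t$, Proposition 2.2 follows with $\bar\mu=\bar\mu_1$. ∎
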